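\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem*{thmA}{Theorem \ref{thm:pure}}
\newtheorem*{thmB}{Theorem \ref{thm:window}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Betti diagrams from lattice points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Engstr\"om and Stamps showed that the Betti diagrams of modules with $2$-linear resolutions are exactly the lattice points of a simplicial cone. We extend this description to resolutions of every shape. Over any field, and for any bounds on the degrees and the codimension, every lattice point far enough from the boundary of the Boij-S\"oderberg cone is the Betti diagram of a module. In particular, all sufficiently large lattice points on the ray of a pure diagram are Betti diagrams, as conjectured by Eisenbud, Fl\o ystad, and Weyman. Points on the boundary must be excluded already for $3$-linear resolutions. The main tool is a class of sheaves on projective space in which a cohomology group can be made to vanish without passing to a multiple.
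\end{abstract}

\maketitle

\section{Introduction}

Which tables of integers occur as the graded Betti numbers of a module over $S=\kk[x_1,\dots,x_n]$? Up to a rational multiple, the answer is known. The conjectures of Boij and S\"oderberg \cite{BS1}, proved in \cite{ES,BS2}, say that the Betti diagrams span the same cone as certain explicit \emph{pure diagrams} $\pi(d_0,\dots,d_l)$. The theory does not control the multiple, however, and a lattice point of the cone need not be a Betti diagram.

Engstr\"om and Stamps \cite{EnS} found a large part of the cone where no lattice point is lost. They proved that the Betti diagrams of modules with pure resolutions of type $(0,2,3,4,\dots)$ are precisely the lattice points of the corresponding cone, and they realized each one by a direct sum of Stanley-Reisner rings of threshold graphs. The diagrams of ideals with $k$-linear resolutions are described in \cite{Murai,HSV,NS}. No lattice point is lost in projective dimension one, by Erman \cite{Erman}, or for Cohen-Macaulay modules of codimension two, by Lin and Lysek \cite{LL}. In general infinitely many are lost \cite{Erman}, and Eisenbud, Erman, and Schreyer \cite{EES} found rays on which only every $p$th lattice point is a Betti diagram. Even a single pure diagram presents a problem. Eisenbud, Fl\o ystad, and Weyman \cite[Conjecture 6.1]{EFW} conjectured that its ray contains only finitely many lattice points that are not Betti diagrams. This is recorded as open in \cite{EES} and \cite[\S 8]{ErS}, and we know of no later solution.

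In this paper, we extend the lattice point description of Engstr\"om and Stamps from the type $(0,2,3,4,\dots)$ to every type. The field $\kk$ is arbitrary.

\begin{thmA}
Let $d_0<\dots<d_s$ be integers and let $0\le c\le s\le n$. There is a constant $\kappa$ such that every diagram $\sum_{l=c}^s c_l\,\pi(d_0,\dots,d_l)$ with integer entries and with all $c_l\ge\kappa$ is the Betti diagram of an $S$-module.
\end{thmA}

For the type $(0,2,3,\dots,n+1)$ and $c=1$, the result of \cite{EnS} is that $\kappa=0$ works. This is false for $3$-linear resolutions, so some constant is needed. The case $c=s$ is the conjecture of Eisenbud, Fl\o ystad, and Weyman.

The hypothesis of purity can be removed as well. A \emph{window} $\Omega$ prescribes a range of degrees for each syzygy module and a lower bound for the codimension. It determines a lattice $\Lambda(\Omega)$ of integer diagrams, a Boij-S\"oderberg cone $\cC(\Omega)$, and a semigroup $\cB(\Omega)$ of Betti diagrams of modules; see Section 2.

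\begin{thmB}
For every window $\Omega$, the semigroup $\cB(\Omega)$ generates the group $\Lambda(\Omega)$, and there is a $\gamma\in\cB(\Omega)$ with
\[\gamma+\bigl(\Lambda(\Omega)\cap\cC(\Omega)\bigr)\subseteq\cB(\Omega).\]
In particular, every lattice point of $\cC(\Omega)$ that is far enough from its relative boundary is the Betti diagram of an $S$-module.
\end{thmB}

Like Eisenbud and Schreyer \cite{ES}, we obtain modules from sheaves on projective space, and a missing degree in the resolution corresponds to a twist of the sheaf with no cohomology. The known constructions create such a twist at the cost of an extra factor in the Betti numbers. We introduce \emph{tame} sheaves, for which every linear map between cohomology groups can be assembled from morphisms of sheaves and their inverses on cohomology. For these there is no extra factor, and a $p$-adic induction then reaches every degree sequence. We do not obtain explicit values of $\kappa$ and $\gamma$ in general.

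Section 2 collects background on Betti diagrams and sheaves. Section 3 encodes diagrams by polynomials and studies the resulting lattices one prime at a time. The main theorems are proved in Section 4. Section 5 returns to $k$-linear resolutions, where $\kappa=1$ suffices, and discusses the boundary.

\section{Preliminaries}

Modules are finitely generated and graded, sheaves are coherent, and $[a,b]$ denotes an interval of integers.

\subsection{Boij-S\"oderberg theory}

A \emph{diagram} is a finitely supported array $\beta=(\beta_{i,j})$ of rational numbers. The \emph{Betti diagram} of $M$ has entries $\beta_{i,j}(M)=\dim\operatorname{Tor}_i^S(M,\kk)_j$. The module $M$ has codimension at least $c$ if and only if $\beta(M)$ satisfies the Herzog-K\"uhl equations
\begin{equation}\label{eq:HK}
\sum_{i,j}(-1)^i j^h\beta_{i,j}=0\qquad(0\le h<c).
\end{equation}
A \emph{degree sequence} of length $l$ is a sequence of integers $\bd=(d_0<\dots<d_l)$. The nonzero entries of the pure diagram $\pi(\bd)$ are
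\[\pi_{i,d_i}(\bd)=\prod_{j\ne0}|d_j-d_0|\Big/\prod_{j\ne i}|d_j-d_i|.\]

\begin{theorem}[\cite{ES,BS2}]\label{thm:BS}
If $\bd$ has length $l\le n$, then a positive multiple of $\pi(\bd)$ is the Betti diagram of a Cohen-Macaulay $S$-module of codimension $l$. The Betti diagram of any $S$-module of codimension at least $c$ is a nonnegative rational combination of pure diagrams of lengths between $c$ and $n$.
\end{theorem}

A \emph{window} $\Omega$ consists of integers $0\le c\le s\le n$ and two degree sequences $(a_0,\dots,a_s)$ and $(b_0,\dots,b_s)$ with $a_i\le b_i$. Its \emph{positions} are the pairs $(i,j)$ with $0\le i\le s$ and $a_i\le j\le b_i$. Let $\Lambda(\Omega)$ be the group of integer diagrams that are supported on these positions and satisfy \eqref{eq:HK}, and let $\cB(\Omega)$ be the set of Betti diagrams of $S$-modules in $\Lambda(\Omega)$. By Theorem \ref{thm:BS}, the cone $\cC(\Omega)$ spanned by $\cB(\Omega)$ is also spanned by the pure diagrams of length at least $c$ that are supported in $\Omega$.

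\subsection{Sheaves on projective space}

From here on $\kk$ is assumed infinite; finite fields are treated in the proof of Theorem \ref{thm:window}. View $\PP^m$ as the space of binary forms of degree $m$. Multiplication of forms is a finite surjection $\mu\colon\PP^a\times\PP^b\to\PP^{a+b}$ with $\mu^*\OO(1)=\OO(1,1)$. For sheaves $E$ on $\PP^a$ and $F$ on $\PP^b$, put $E*F=\mu_*(E\boxtimes F)$. This product is exact in each variable, is associative and commutative up to isomorphism, and satisfies
\[H^*\bigl((E*F)(-t)\bigr)=H^*(E(-t))\otimes H^*(F(-t)).\]
In particular, the polynomial $\chi_E(t)=\chi(E(-t))$ is multiplicative.

We work with an interval $J=[0,N]$, where $N\geq1$ is chosen in each application. For a finite set $C$ of integers, let $\nu_C(t)=\#\{z\in C: z<t\}$. A sheaf $E$ \emph{has roots} $C\subseteq J$ if, for $t\in J$,
\[H^i(E(-t))=0\quad\text{unless } t\notin C \text{ and } i=\nu_C(t).\]
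We then write $V_tE=H^{\nu_C(t)}(E(-t))$ for $t\in J\setminus C$. This property is closed under extensions. If $E$ and $F$ have disjoint sets of roots $C$ and $C'$, then $E*F$ has roots $C\cup C'$ and $V_t(E*F)=V_tE\otimes V_tF$.

On $\PP^1$, let $L_y=\OO(y-1)$, which has roots $\{y\}$ when $y\in J$. The line bundle $L=L_{N+1}$ and all torsion sheaves have roots $\emptyset$. For $z\in J$ we fix an exact sequence
\begin{equation}\label{eq:LQ}
0\to L_z\to L\to Q_z\to0
\end{equation}
with $Q_z$ torsion. Let $\OO_x$ be the structure sheaf of a fixed rational point of $\PP^1$. Let $\Sigma_C$ be the product of the $L_z$ with $z\in C$, a sheaf on $\PP^{|C|}$ with roots $C$, and put $R_C=\Sigma_C*\OO_x$. Note that $V_tR_C\ne0$ for every $t\in J\setminus C$.

The next lemma uses the pairing between resolutions and sheaves from \cite{ES}.

\begin{lemma}\label{lem:rigid}
Let $G$ be a bounded complex of sheaves on $\PP^m$, and let $Z$ be a set of $m$ integers such that $G(-z)$ has no hypercohomology for $z\in Z$. For every integer $t\notin Z$, we have $H^{i+\nu_Z(t)}(G(-t))\ne0$ if and only if the cohomology sheaf $\mathcal H^i(G)$ is nonzero.
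\end{lemma}

\begin{proof}
This holds for $t\ll0$ by Serre's theorems, so it suffices to compare two integers $t<t'$ outside $Z$. List $Z\cup\{t,t'\}$ as $e_0<\dots<e_{m+1}$. Theorem \ref{thm:BS} gives an exact sequence
\[0\to\OO(-e_{m+1})^{\beta_{m+1}}\to\dots\to\OO(-e_0)^{\beta_0}\to0\]
on $\PP^m$ with all $\beta_j>0$. Tensoring with $G$ gives a spectral sequence converging to zero whose $j$th column is $H^*(G(-e_j))^{\beta_j}$. Only the columns $j=\nu_Z(t)$ and $j=\nu_Z(t')+1$ can be nonzero, so the differential between them is an isomorphism. It maps $H^{i+\nu_Z(t')}(G(-t'))^{\beta_{\nu_Z(t')+1}}$ to $H^{i+\nu_Z(t)}(G(-t))^{\beta_{\nu_Z(t)}}$.
\end{proof}

\section{Betti diagrams as polynomials}

We first pass from sheaves to modules. The construction is an instance of the geometric technique of Kempf, Lascoux, and Weyman \cite{Weyman}, and is close to the one in \cite{ES}.

\begin{lemma}\label{lem:module}
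For a sheaf $G$ on $\PP^m$, put $\beta_{i,t}=\binom Nt\dim H^{t-i}(G(-t))$ for $t\in J$ and $i\in\ZZ$. If $\beta_{i,t}=0$ unless $0\le i\le n$, then $\beta$ is the Betti diagram of an $S$-module.
\end{lemma}

\begin{proof}
Let $y_0,\dots,y_m$ be coordinates on $\PP^m$, and let $P=\kk[x_{ij}:1\le i\le N,\ 0\le j\le m]$. On $\operatorname{Spec}P\times\PP^m$, let $K$ be the Koszul complex of the forms $f_i=\sum_jx_{ij}y_j$, tensored with the pullback of $G$. Where $y_j\ne0$, the $f_i/y_j$ can replace the $x_{ij}$ as coordinates, so $K$ is a resolution of a sheaf. Hence $R\Gamma(K)$ is represented by a minimal finite complex $F$ of graded free $P$-modules with $H_i(F)=0$ for $i>0$. The terms of $K$ are flat over $P$, and the differential of $K\otimes_P\kk$ is zero. So $F\otimes_P\kk$ is the sum of the spaces $H^j(G(-t))^{\binom Nt}$, placed in homological degree $t-j$ and internal degree $t$. Thus $F$ is the minimal resolution of a $P$-module with Betti diagram $\beta$. If $P$ has more than $n$ variables, reduce modulo a regular sequence of general linear forms, which is possible since $F$ has length at most $n$. If it has fewer, adjoin variables.
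\end{proof}

For a finite nonempty set $D\subseteq\ZZ$ and $d\in D$, let
\[w_D(d)=\prod_{d'\in D\setminus d}(d'-d),\qquad \ell(D)=\operatorname{lcm}\{|w_D(d)|:d\in D\}.\]
The \emph{coordinates} of a polynomial $g\in\mathbb Q[t]$ are the numbers $g(d)/w_D(d)$. By Lagrange interpolation, a function $f\colon D\to\mathbb Q$ satisfies $\sum_df(d)d^h=0$ for $0\le h<c$ if and only if it is the coordinate vector of a polynomial of degree at most $|D|-1-c$. For $0\le r<|D|$, let $\Lambda_r(D)$ be the group of polynomials of degree at most $r$ with integer coordinates. For example, $\Lambda_0(D)=\ell(D)\ZZ$.

Suppose that $D\subseteq J$, that $G$ is a sheaf on $\PP^{|J\setminus D|+r}$, and that $\chi_G$ vanishes on $J\setminus D$. Define $g_G^D$ by
\[N!\,\chi_G(t)=g_G^D(t)\prod_{z\in J\setminus D}(z-t).\]
Since $w_J(d)=(-1)^dd!(N-d)!$, we have
\begin{equation}\label{eq:coord}
\frac{g_G^D(d)}{w_D(d)}=(-1)^d\binom Nd\chi_G(d)=\sum_i(-1)^i\beta_{i,d},
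\end{equation}
where $\beta$ is the array in Lemma \ref{lem:module}. In particular, $g_G^D\in\Lambda_r(D)$.

Now fix a prime $p$. Let $v$ be the $p$-adic valuation, and let a subscript $(p)$ denote localization at $p$. For a set $F$ of $m$ integers, put
\[\Delta(F)=\prod_{f<f'}(f'-f),\qquad\delta(F)=v(\Delta(F))-v(\Delta([0,m-1])).\]
Then $\delta(F)\geq0$ is the valuation of the determinant of the vectors
\[u_m(f)=\textstyle\left(\binom f0,\dots,\binom f{m-1}\right),\qquad f\in F,\]
and $u_m(0),\dots,u_m(m-1)$ is a basis of $\ZZ^m$. Let $\varepsilon(D)=\min_{d\in D}\delta(D\setminus d)$, and call $d$ a \emph{peak} of $D$ if it attains this minimum. Since $\Delta(D)=\pm w_D(d)\Delta(D\setminus d)$, the peaks are the elements with $v(w_D(d))=v(\ell(D))$.

For $F\subsetneq D$, let $g_F=\ell(D\setminus F)\prod_{e\in F}(e-t)$, and write $g_e$ when $F=\{e\}$. The coordinates of $g_F$ are $0$ on $F$ and $\ell(D\setminus F)/w_{D\setminus F}(d)$ elsewhere. They are therefore integers, and they are prime to $p$ at the peaks of $D\setminus F$.

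\begin{lemma}\label{lem:gen}
\begin{enumerate}
\item The $g_F$ with $|F|=r$ generate $\Lambda_r(D)_{(p)}$.
\item If $\{e,e'\}$ minimizes $\delta(D\setminus\{e,e'\})$ among all pairs in $D$, then $g_e$ and $g_{e'}$ generate $\Lambda_1(D)_{(p)}$, and $\varepsilon(D\setminus e)=\varepsilon(D\setminus e')=\delta(D\setminus\{e,e'\})$.
\item If $|D|\geq2$ and $e$ is a peak of $D$, then $\ell(D)$ and $g_e$ generate $\Lambda_1(D)_{(p)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element of $\Lambda_r(D)_{(p)}$ that vanishes on a set $F$ of size $r$ is a rational multiple of $g_F$. It is then a $\ZZ_{(p)}$-multiple, because $g_F$ has a unit coordinate. Now $\Lambda_r(D)_{(p)}$ is a direct summand of $\ZZ_{(p)}^D$ of rank $r+1$, so it projects isomorphically onto some $r+1$ coordinates. Each member of the corresponding basis vanishes at $r$ points of $D$, which proves (1). In (2), $e$ is a peak of $D\setminus e'$ and $e'$ is a peak of $D\setminus e$. This gives the values of $\varepsilon$, and shows that $g_{e'}$ has a unit coordinate at $e$. In (3), the constant $\ell(D)$ has a unit coordinate at $e$. In both cases, any element can be made to vanish at $e$ by subtracting a multiple of this polynomial.
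\end{proof}

The next lemma shows that an element $e$ becomes $p$-adically invisible once it is completed to a full system of residues.

\begin{lemma}\label{lem:pad}
Let $\emptyset\ne D\subseteq[0,T]$, let $e\in[0,T]\setminus D$, and let $q>T$ be a power of $p$. Put $B=[T+1,T+q]\setminus\{e+q\}$ and $D^+=D\cup\{e\}\cup B$. Then
\[v(\ell(D^+))=v(\ell(D))+v(q!)\quad\text{and}\quad\varepsilon(D^+)=\varepsilon(D).\]
If $d$ is a peak of $D$, then $d$ and $d+q$ are peaks of $D^+$.
\end{lemma}

\begin{proof}
The set $\Gamma=B\cup\{e\}$ is a complete system of residues modulo $q$, and its member congruent to $d\in D$ is $d+q$. Hence $\sum_{y\in\Gamma}v(y-d)=v(q!)$ and
\[v(w_{D^+}(d))=v(w_D(d))+v(q!).\]
For $y\in\Gamma$, choose $d\in D$ maximizing $v(y-d)$. Then $v(y-d)\le v(q)$, since $0<|y-d|<2q$. Also $v(y-d')\le v(d-d')$ for $d'\in D\setminus d$, by the ultrametric inequality. So
\[v(w_{D^+}(y))=v((q-1)!)+\sum_{d'\in D}v(y-d')\le v(q!)+v(w_D(d)),\]
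with equality if $y=d+q$. This proves the claims about $\ell$ and peaks.

Let $F=D\setminus d$ for a peak $d$, and let $m=|F|<q$. We have $v(\Delta(F\cup\Gamma))=v(\Delta(F))+v(\Delta(\Gamma))+m\,v(q!)$. The same formula holds with $[0,m-1]$ and $[m,m+q-1]$ in place of $F$ and $\Gamma$, and $v(\Delta(\Gamma))$ is the same for all complete systems of residues modulo $q$. Hence $\varepsilon(D^+)=\delta(F\cup\Gamma)=\delta(F)=\varepsilon(D)$.
\end{proof}

\section{Betti diagrams from sheaves}

In this section we define tame sheaves and show that a root can be added to them at no cost. We then construct, for each degree sequence and each prime $p$, a pure resolution whose Betti numbers are not all divisible by $p$, and deduce the main theorems.

\subsection{Tame sheaves}

A \emph{family} over $C\subseteq J$ is a class $\cS$ of sheaves on $\PP^{|C|+1}$ with roots $C$ that contains $R_C$ and is closed under isomorphisms and finite direct sums. Fix $t\in J\setminus C$. A morphism $h$ in $\cS$ is \emph{$t$-invertible} if $V_t(h)$ is bijective. For $X,Y\in\cS$, a linear map $\varphi\colon V_tX\to V_tY$ is \emph{rational} if
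\[\varphi=V_t(f')\,V_t(h)^{-1}\,V_t(f)\]
for some morphisms $f\colon X\to U'$, $h\colon U\to U'$, and $f'\colon U\to Y$ in $\cS$ with $h$ $t$-invertible. Maps induced by morphisms are rational, and a rational map stays rational when $\cS$ is enlarged.

The calculus in the next lemma comes from Cohn's theory of universal localization \cite{Cohn}. Its use to remove common factors was suggested by work on noncommutative rank \cite{IQS,DM}, although we need no result from those papers.

\begin{lemma}\label{lem:rational}
\begin{enumerate}
\item Linear combinations and composites of rational maps are rational.
\item If $\varphi\colon V_tX\to V_tY$ is rational and bijective, then $\varphi^{-1}$ is rational, and there are $t$-invertible morphisms $U\to U'$ and $U\oplus X\to U'\oplus Y$ in $\cS$.
\item Let $F$ be a sheaf on $\PP^{|C'|}$ with roots $C'$ disjoint from $C\cup\{t\}$. If $\varphi$ is rational, then $\id_{V_tF}\otimes\varphi$ is rational in any family containing $F*\cS$.
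\end{enumerate}
\end{lemma}

\begin{proof}
We omit $V_t$ from the notation. For linear combinations use $h_1\oplus h_2$. For composites,
\[f_2'h_2^{-1}f_2\,f_1'h_1^{-1}f_1=\begin{pmatrix}0&f_2'\end{pmatrix}\begin{pmatrix}h_1&0\\-f_2f_1'&h_2\end{pmatrix}^{-1}\begin{pmatrix}f_1\\0\end{pmatrix}.\]
In (2), the morphism $\left(\begin{smallmatrix}h&f\\f'&0\end{smallmatrix}\right)\colon U\oplus X\to U'\oplus Y$ is $t$-invertible, and the lower right block of its inverse is $-\varphi^{-1}$. Part (3) follows from the K\"unneth formula.
\end{proof}

Call $G\in\cS$ \emph{full} at $t$ if all linear maps $V_tG\to V_tR_C$ and $V_tR_C\to V_tG$ are rational. Direct sums of full sheaves are full. Since $V_tR_C\ne0$, every linear map between the $V_t$ of two full sheaves is rational.

\begin{lemma}\label{lem:full}
Suppose that $R_C$ is full at $t$. Then $G\in\cS$ is full at $t$ if either
\begin{enumerate}
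\item[(a)] $V_tG$ is spanned by the images of rational maps from full sheaves, or
\item[(b)] the rational maps from $V_tG$ to full sheaves have no common kernel.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a=\dim V_tR_C$ and $b=\dim V_tG$. In case (a) there is a rational surjection $V_tF\to V_tG$ with $F$ full. Choose a linear map $V_t(R_C^b)\to V_t(F^a)$ whose composite with $V_t(F^a)\to V_t(G^a)$ is bijective. The composite is rational, and hence so is its inverse. Thus $G^a$ is full, and so is its summand $G$. In case (b), start from a rational injection $V_tG\to V_tF$ and reverse the arrows.
\end{proof}

A family over $C$ is \emph{complete} if all its members are full at all $t\in J\setminus C$.

\begin{lemma}\label{lem:line}
The family $\cS_0$ over $\emptyset$ generated by $L$ and the torsion sheaves on $\PP^1$ is complete.
\end{lemma}

\begin{proof}
The sheaf $R_\emptyset=\OO_x$ is full because $\dim V_t\OO_x=1$. The space $V_tL$ consists of the forms of degree $N-t$ in coordinates $\xi,\eta$. Restriction of $L$ to the subscheme $\xi^{N-t+1}=0$ is $t$-invertible. Multiplication by $\xi/\eta$ on that subscheme therefore gives a rational endomorphism of $V_tL$, which is a nilpotent Jordan block in the monomial basis. Exchanging $\xi$ and $\eta$ gives its transpose. These two matrices generate all endomorphisms of $V_tL$. Since $L\to\OO_x$ is nonzero on $V_t$, the sheaf $L$ is full by Lemma \ref{lem:full}(b). If $P$ is torsion, choose a form in $V_tL$ that does not vanish on its support. Every element of $V_tP$ is the image of this form under a morphism $L\to P$, so $P$ is full by Lemma \ref{lem:full}(a).
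\end{proof}

The following lemma is the core of the construction. Let $z\in J\setminus C$ and $Z=C\cup\{z\}$, and let
\begin{equation}\label{eq:EAA}
0\to E\to A\to A'\to0
\end{equation}
be an exact sequence on $\PP^{|Z|}$ in which $A$ and $A'$ have roots $C$ and $E$ has roots $Z$. For $t\in J\setminus Z$, it induces exact sequences
\begin{align*}
0\to V_tE\xrightarrow{\ \iota\ }V_tA\to V_tA'\to0&\qquad(t<z),\\
0\to V_tA\to V_tA'\xrightarrow{\ \partial\ }V_tE\to0&\qquad(t>z).
\end{align*}
The sequence \eqref{eq:LQ} is a special case. Let $W$ be the kernel of the surjection $A*L\to A'*Q_z$. Factoring this surjection in two ways gives exact sequences
\[0\to E*L\to W\to A'*L_z\to0,\qquad0\to A*L_z\to W\to E*Q_z\to0.\]
In particular, $W$ has roots $Z$.

\begin{lemma}\label{lem:core}
In any family over $Z$ that contains $W$, $A*L_z$, $A'*L_z$, and $E*\cS_0$, the following hold for $t\in J\setminus Z$.
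\begin{enumerate}
\item Let $t<z$. For every $l\in V_tL_z$, the map $V_t(E*\OO_x)\to V_t(A*L_z)$ given by $e\mapsto\iota(e)\otimes l$ is rational. The map $V_t(E*L)\oplus V_t(A*L_z)\to V_tW$ is surjective.
\item Let $t>z$. For every functional $\lambda$ on $V_tL_z$, the map $V_t(A'*L_z)\to V_t(E*\OO_x)$ given by $a\otimes l\mapsto\lambda(l)\,\partial a$ is rational. The map $V_tW\to V_t(A'*L_z)\oplus V_t(E*Q_z)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $V$ for $V_t$. By Lemmas \ref{lem:line} and \ref{lem:rational}(3), the map $\id_{VE}\otimes\sigma$ is rational for every linear map $\sigma\colon VP\to VP'$ with $P,P'\in\cS_0$.

(1) Here $VW$ is the kernel of $VA\otimes VL\to VA'\otimes VQ_z$, so
\[VW=VE\otimes VL+VA\otimes VL_z.\]
Choose an injection $\sigma\colon V(\OO_x^r)\to VL$ onto a complement of $VL_z$. It gives a rational bijection $V(E*\OO_x^r)\oplus V(A*L_z)\to VW$. The second component of its inverse is a rational map $VW\to V(A*L_z)$ that is the identity on $VA\otimes VL_z$. Compose this with the rational map $V(E*\OO_x)\to V(E*L)\to VW$ given by $e\mapsto e\otimes l$.

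(2) Here the connecting homomorphism identifies
\[VW=(VA'\otimes VQ_z)/(VA\otimes VL).\]
By its naturality, the maps to $V(A'*L_z)$ and $V(E*Q_z)$ are $\id\otimes\partial$ and $\partial\otimes\id$, up to sign. Choose $\tau\colon VQ_z\to V(\OO_x^r)$ that is bijective on the subspace $VL$, and let $K=\ker\tau$. Then $\partial$ maps $K$ isomorphically to $VL_z$, and $VW\cong(VA'\otimes K)\oplus(VE\otimes VL)$. Hence
\[(\id\otimes\partial,\ \partial\otimes\tau)\colon VW\to V(A'*L_z)\oplus V(E*\OO_x^r)\]
is a rational bijection. This proves the injectivity claim. The inverse of the bijection gives a rational map $V(A'*L_z)\to VW$ sending $a\otimes\partial y$ to the class of $a\otimes y$, for $y\in K$. Compose this with the rational map $\partial\otimes(\lambda\partial)\colon VW\to V(E*\OO_x)$.
\end{proof}

\begin{proposition}\label{prop:tame}
For every $C\subseteq J$ there is a largest complete family $\cT(C)$ over $C$. If $B\subseteq J$ is disjoint from $C$, then $\Sigma_B*\cT(C)\subseteq\cT(B\cup C)$.
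\end{proposition}

\begin{proof}
The family generated by any nonempty collection of complete families is complete, so for the first claim it suffices to find one. For $C=\emptyset$ this is Lemma \ref{lem:line}.

For $C=\{z\}$, apply Lemma \ref{lem:core} to the sequence \eqref{eq:LQ}, and let $\cS_z$ be generated by $W$ and $L_z*\cS_0$. If $t<z$, follow the maps in part (1) by rational maps $V_t(L*L_z)\to V_t(\OO_x*L_z)$. This gives every rank one map $V_t(L_z*\OO_x)\to V_t(\OO_x*L_z)$. If $t>z$, precede the maps in part (2) by rational maps $V_t(\OO_x*L_z)\to V_t(Q_z*L_z)$. This gives every rank one map in the other direction. Since $L_z*\OO_x\cong\OO_x*L_z$, the sheaf $R_{\{z\}}$ is full. By Lemmas \ref{lem:line}, \ref{lem:rational}(3), and \ref{lem:full}(a), the members of $L_z*\cS_0$ are full. Then $W$ is full by Lemmas \ref{lem:core} and \ref{lem:full}. So $\cS_z$ is complete.

For general $C$, take the family generated by the classes $\Sigma_{C\setminus z}*\cS_z$ for $z\in C$. By Lemma \ref{lem:rational}(3), every endomorphism of a single factor of $V_tR_C=\bigotimes_{z\in C}V_tL_z$ is rational. These generate all endomorphisms, so $R_C$ is full. For $G\in\cS_z$, the space $V_t(\Sigma_{C\setminus z}*G)$ is spanned by the images of rational maps from $\Sigma_{C\setminus z}*R_{\{z\}}\cong R_C$. Hence the family is complete by Lemma \ref{lem:full}(a).

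Since $\Sigma_B*R_C\cong R_{B\cup C}$, the last argument also shows that the family generated by $\cT(B\cup C)$ and $\Sigma_B*\cT(C)$ is complete.
\end{proof}

We call the members of $\cT(C)$ \emph{tame}. A sheaf $E$ on $\PP^{|Z|}$ with roots $Z$ is \emph{good} if $E*\OO_x$ is tame.

\begin{proposition}\label{prop:root}
\begin{enumerate}
\item If $E$ is good with roots $Z$ and $B\subseteq J\setminus Z$, then $E*\cT(B)\subseteq\cT(Z\cup B)$.
\item Let $t_1<z<t_2$ lie in $J\setminus C$, and let $X,Y\in\cT(C)$ satisfy $\chi_X(z)=\chi_Y(z)$. Then $\chi_X-\chi_Y=\chi_E-\chi_{E'}$ for some good sheaves $E,E'$ with roots $C\cup\{z\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Work in the family generated by $\cT(Z\cup B)$ and $E*\cT(B)$. For $G\in\cT(B)$, the space $V_t(E*G)$ is spanned by the images of rational maps from $E*R_B\cong\Sigma_B*(E*\OO_x)$, which is tame by Proposition \ref{prop:tame}. So the family is complete.

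(2) The spaces $V_zX$ and $V_zY$ have the same dimension, and every bijection between them is rational. Lemma \ref{lem:rational}(2) gives $z$-invertible morphisms $U\oplus X\to U'\oplus Y$ and $U\to U'$ of tame sheaves. It therefore suffices to show that every $z$-invertible morphism $A\to A'$ in $\cT(C)$ is surjective, and that its kernel $E$ is good with roots $Z=C\cup\{z\}$.

Let $G$ be the complex $A\to A'$ in degrees $0$ and $1$. It lives on $\PP^{|Z|}$ and satisfies the hypothesis of Lemma \ref{lem:rigid}. The hypercohomology of $G(-t_2)$ lies in degrees at most $\nu_C(t_2)+1=\nu_Z(t_2)$, so $\mathcal H^1(G)=0$. Thus we have an exact sequence \eqref{eq:EAA}, and $E$ has roots $Z$ by Lemma \ref{lem:rigid}.

Now work in the family generated by $\cT(Z)$, $W$, and $E*\cS_0$. The sheaves $A*L_z$ and $A'*L_z$ are tame by Proposition \ref{prop:tame}. Since $V_tL_z\ne0$ for $t\ne z$, Lemmas \ref{lem:core} and \ref{lem:full} show that $E*\OO_x$ is full at every $t\in J\setminus Z$. As in the previous proof, the members of $E*\cS_0$ are then full, and so is $W$. Hence the family is complete and $E$ is good.
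\end{proof}

Our building blocks are line bundles. Say that a sheaf $X$ has \emph{type} $(B,j)$ if, for $t\in J$, the sheaf $X(-t)$ has no cohomology when $t\in B$, and otherwise has cohomology only in degree $\nu_B(t)$ for $t\le j$ and only in degree $\nu_B(t)+1$ for $t>j$. Having type $(B,N)$ is the same as having roots $B$.

\begin{lemma}\label{lem:block}
Let $T\ge0$ and $q\geq1$, let $\Gamma=[T+1,T+q]\subseteq J$, and let $O=\OO_{\PP^q}(T)$, so that $\chi_O(t)=\frac1{q!}\prod_{z\in\Gamma}(z-t)$. Let $y\in\Gamma$ and $B=\Gamma\setminus y$.
\begin{enumerate}
\item The sheaf $O$ is good with roots $\Gamma$.
\item There are $X,Y\in\cT(B)$ with $\chi_O=\chi_X-\chi_Y$.
\item For each $j\in[0,T]$, there are sheaves $X,Y$ on $\PP^q$ of type $(B,j)$ with $\chi_O=\chi_X-\chi_Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sheaf $O$ has roots $\Gamma$. Its pullback to $(\PP^1)^q$ embeds in $L_{T+1}\boxtimes\dots\boxtimes L_{T+q}$, which gives an exact sequence
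\[0\to O\to\Sigma_\Gamma\to K\to0.\]
By Lemma \ref{lem:rigid}, $K$ has roots $\Gamma$. So $O*\OO_x\to R_\Gamma$ is injective on every $V_t$, and (1) follows from Lemma \ref{lem:full}(b).

(2) Let $X=\Sigma_B*L$. It contains $\Sigma_B*L_y\cong\Sigma_\Gamma$, and we put $Y=X/O$. There are exact sequences
\[0\to O\to X\to Y\to0,\qquad0\to K\to Y\to\Sigma_B*Q_y\to0,\]
in which $X$ and $\Sigma_B*Q_y$ are tame. For $t\in B$, all terms have no cohomology after twisting by $-t$. Let $t\in J\setminus B$. If $t\le y$, the second sequence shows that $Y(-t)$ has cohomology only in degree $\nu_B(t)$, and the first shows that $V_tX\to V_tY$ is surjective. If $t>y$, then $O(-t)$ and $K(-t)$ have cohomology only in degree $\nu_B(t)+1$. The first sequence then shows that $Y(-t)$ has cohomology only in degree $\nu_B(t)$, and the second shows that $V_tY\to V_t(\Sigma_B*Q_y)$ is injective. So $Y$ is tame by Lemma \ref{lem:full}.

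(3) With $b=y-j-1$, there is an exact sequence $0\to L_j^b\to L_{j+1}^{b+1}\to L_y\to0$. The sheaves $Y=\Sigma_B*L_j^b$ and $Y'=\Sigma_B*L_{j+1}^{b+1}$ have type $(B,j)$. Let $X$ be the preimage of $O$ under $Y'\to\Sigma_\Gamma$, so that
\[0\to Y\to X\to O\to0,\qquad0\to X\to Y'\to K\to0\]
are exact. The first sequence shows that $X(-t)$ has the required cohomology when $t\le j$ or $t\ge y$. The second shows this when $j<t<y$.
\end{proof}

\subsection{Betti diagrams on a pure ray}

Let $D=\{0=d_0<\dots<d_s\}$ with $s\le n$, and let $E$ be a good sheaf with roots $J\setminus D$. Then $g_E^D$ is a constant divisible by $\ell(D)$. Lemma \ref{lem:module} and \eqref{eq:coord} give a pure resolution with Betti numbers $g_E^D/|w_D(d_i)|$. The next proposition says that $E$ can be chosen so that these are not all divisible by $p$. It is essential for the induction that the size of $D$ is unrestricted.

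\begin{proposition}\label{prop:ray}
Let $D$ be a finite set of integers with $\min D=0$, and let $p$ be a prime. Whenever $N+1$ is a sufficiently large power of $p$, there is a good sheaf $E$ with roots $J\setminus D$ such that $v(g_E^D)=v(\ell(D))$.
\end{proposition}

\begin{proof}
Let $|D|=m+1$ and $T=\max D$, and call the elements of $[0,T]\setminus D$ \emph{gaps}. We induct on the triple
\[\bigl(\text{number of gaps},\ \varepsilon(D),\ \delta(D\setminus T)\bigr),\]
ordered lexicographically. If there are no gaps, then $\ell(D)=m!$. The sheaf $E=\OO_{\PP^{N-m}}(m)$ is good by Lemma \ref{lem:block}(1), and $g_E^D=N(N-1)\cdots(N-m+1)$ has valuation $v(m!)$.

Suppose there is a gap, so that $1\le m<T$. We will choose a gap $z$ below. Put $D'=D\cup\{z\}$ and $C=J\setminus D'$. Let $\mathcal M\subseteq\Lambda_1(D')_{(p)}$ be the $\ZZ_{(p)}$-span of the $g_X^{D'}$ with $X\in\cT(C)$. The polynomials $g_e$ are taken with respect to $D'$.

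It suffices to prove that $\mathcal M=\Lambda_1(D')_{(p)}$. Indeed, $\mathcal M$ then contains $g_z=\ell(D)(z-t)$. So there are $X,Y\in\cT(C)$ and an integer $a$ prime to $p$ with
\[g_X^{D'}-g_Y^{D'}=a\,\ell(D)(z-t).\]
Since $0<z<T$, Proposition \ref{prop:root}(2) gives good sheaves $E,E'$ with roots $J\setminus D$ and $g_E^D-g_{E'}^D=a\,\ell(D)$. Both terms are divisible by $\ell(D)$, so one of them has valuation $v(\ell(D))$.

The set $D'$ has fewer gaps than $D$, so the proposition holds for it. Multiplying the resulting good sheaf by $\OO_x$ shows that $\ell(D')\in\mathcal M$. Next, fix a power $q>T$ of $p$ with $v(q)\ge v(\ell(D'))$. For $e\in D'$, let
\[B_e=[T+1,T+q]\setminus\{e+q\},\qquad D_e=D'\cup B_e.\]
In the notation of Lemma \ref{lem:pad}, $D_e=(D'\setminus e)^+$. This set has as many gaps as $D$ if $e\ne T$, and one fewer if $e=T$. We claim that
\begin{equation}\label{eq:claim}
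\text{if the proposition holds for $D_e$, then $g_e\in\mathcal M$.}
\end{equation}
Let $E$ be the good sheaf for $D_e$, and let $X,Y\in\cT(B_e)$ be given by Lemma \ref{lem:block}(2) with $y=e+q$. Then $E*X$ and $E*Y$ lie in $\cT(C)$ by Proposition \ref{prop:root}(1), and
\[g_{E*X}^{D'}-g_{E*Y}^{D'}=\frac{g_E^{D_e}}{q!}\,(e+q-t).\]
By Lemma \ref{lem:pad}, this is a unit multiple of $g_e+q\,\ell(D'\setminus e)$. The constant $q\,\ell(D'\setminus e)$ lies in $\mathcal M$ because $\ell(D')$ does, and \eqref{eq:claim} follows. In particular, $g_T\in\mathcal M$ by induction. We now choose $z$.

\emph{Case 1: $\delta(D\setminus T)=0$.} The vectors $u_m(d)$ with $d\in D\setminus T$ are independent modulo $p$, and hence so are the vectors $u_{m+1}(d)$. Some $u_{m+1}(z)$ with $z\in[0,m]$ completes the latter to a basis modulo $p$. This $z$ is a gap, since $m<T$, and $\delta(D'\setminus T)=0$. So $T$ is a peak of $D'$. By Lemma \ref{lem:gen}(3), $\ell(D')$ and $g_T$ generate $\Lambda_1(D')_{(p)}$.

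\emph{Case 2: $\delta(D\setminus T)>0=\varepsilon(D)$.} The vectors $u_m(d)$ with $d\in D\setminus T$ span a hyperplane modulo $p$. Choose $z\in[0,m-1]$ with $u_m(z)$ outside it. Then $z$ is a gap, and $\delta(D'\setminus\{e,T\})=0$ for some $e\in D'\setminus T$. By Lemma \ref{lem:gen}(2), $g_e$ and $g_T$ generate $\Lambda_1(D')_{(p)}$. Moreover, $\varepsilon(D'\setminus e)=0$ and $T$ is a peak of $D'\setminus e$. By Lemma \ref{lem:pad}, $\varepsilon(D_e)=0$ and $T+q=\max D_e$ is a peak of $D_e$. So the last two entries of the triple of $D_e$ vanish, and $g_e\in\mathcal M$ by induction and \eqref{eq:claim}.

\emph{Case 3: $\varepsilon(D)>0$.} The vectors $u_m(d)$ with $d\in D$ span a submodule of index $p^{\varepsilon(D)}$ in $\ZZ_{(p)}^m$. Choose $z\in[0,m-1]$ with $u_m(z)$ outside it. Then $z$ is a gap, and adding it lowers the index. So a pair $\{e,e'\}$ minimizing $\delta(D'\setminus\{e,e'\})$ has $\delta(D'\setminus\{e,e'\})<\varepsilon(D)$. By Lemmas \ref{lem:gen}(2) and \ref{lem:pad}, the polynomials $g_e$ and $g_{e'}$ generate $\Lambda_1(D')_{(p)}$, and $\varepsilon(D_e)=\varepsilon(D_{e'})<\varepsilon(D)$. So $g_e,g_{e'}\in\mathcal M$ by induction and \eqref{eq:claim}.

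Each case uses the induction hypothesis for at most four sets, none of which depends on $N$. All of them can therefore be used with the same large $N$.
\end{proof}

\begin{example}
Let $D=\{0,1,3,4\}$ and $p=2$. Here $\ell(D)=12$, and the smallest integer point on the ray has entries $1,2,2,1$. It is not a Betti diagram, since two independent linear forms have a linear syzygy. Case 1 applies with $z=2$, $\ell(D')=24$, and $g_4=6(4-t)$. The identity $12(2-t)=2g_4-24$ leads to a module whose Betti numbers are an odd multiple of $1,2,2,1$.
\end{example}

\subsection{Betti diagrams in a window}

We now have what we need for the main results.

\begin{theorem}[Main Theorem, Part 1]\label{thm:window}
Let $\kk$ be any field. For every window $\Omega$, the semigroup $\cB(\Omega)$ generates the group $\Lambda(\Omega)$, and there is a $\gamma\in\cB(\Omega)$ with
\[\gamma+\bigl(\Lambda(\Omega)\cap\cC(\Omega)\bigr)\subseteq\cB(\Omega).\]
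In particular, every lattice point of $\cC(\Omega)$ that is far enough from its relative boundary is the Betti diagram of an $S$-module.
\end{theorem}

\begin{proof}
After a shift of degrees, $a_0=0$. Let $\mathcal G$ be the group generated by $\cB(\Omega)$, and fix a prime $p$. In Steps 1--3 we show that $\mathcal G_{(p)}=\Lambda(\Omega)_{(p)}$, assuming at first that $\kk$ is infinite.

\emph{Step 1: one position in each degree.} Let $D=\bigcup_i[a_i,b_i]$, and for $j\in D$ let $i(j)=\max\{i:a_i\le j\}$. Each $(i(j),j)$ is a position of $\Omega$, and we call the set of these positions the \emph{path}. The function $i(j)$ is weakly increasing and takes every value in $[0,s]$. Call $j\in D$ a \emph{break} if it is not the largest element of $D$ with its value of $i(j)$. There are $|D|-1-s$ breaks. Put $r=|D|-1-c$. The formula
\[(-1)^{i(j)}\beta_{i(j),j}=g(j)/w_D(j)\]
identifies the elements of $\Lambda(\Omega)$ supported on the path with $\Lambda_r(D)$. We show that they lie in $\mathcal G_{(p)}$.

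Fix $F=\{e_1,\dots,e_r\}\subseteq D$, and let $T_0=\max D$. For $h=1,\dots,r$, choose a power $q_h>T_{h-1}$ of $p$ with $v(q_h)>v(\ell(D))$, and put
\[T_h=T_{h-1}+q_h,\qquad B_h=[T_{h-1}+1,T_h]\setminus\{e_h+q_h\}.\]
Let $D^*=D\cup B_1\cup\dots\cup B_r$. Applying Lemma \ref{lem:pad} $r$ times, starting from $D\setminus F$, gives
\[v(\ell(D^*))=v(\ell(D\setminus F))+\sum_hv(q_h!).\]
Let $E$ be given by Proposition \ref{prop:ray} for $D^*$, with $N\ge T_r$. Let $j_1,\dots,j_r$ list the breaks followed by $s-c$ copies of $N$. By Lemma \ref{lem:block}(2) and (3), there are sheaves $X_h,Y_h$ on $\PP^{q_h}$ of type $(B_h,j_h)$ with
\[\chi_{X_h}-\chi_{Y_h}=\frac{e_h+q_h-t}{q_h!}\prod_{z\in B_h}(z-t).\]
Consider a product $G=E*G_1*\dots*G_r$ with $G_h\in\{X_h,Y_h\}$. It is a sheaf on $\PP^{|J\setminus D|+r}$. For $t\in J\setminus D$, the twist $G(-t)$ has no cohomology. For $t\in D$, it has cohomology only in degree
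\[\nu_{J\setminus D}(t)+\#\{\text{breaks less than }t\}=t-i(t).\]
By Lemma \ref{lem:module} and \eqref{eq:coord}, the polynomial $g_G^D\in\Lambda_r(D)$ corresponds to a Betti diagram supported on the path. The alternating sum of these $2^r$ polynomials is a unit multiple of
\[\ell(D\setminus F)\prod_h(e_h+q_h-t).\]
This is congruent to $g_F$ modulo $p\Lambda_r(D)_{(p)}$, because $v(q_h)>v(\ell(D))$. Lemma \ref{lem:gen}(1) and Nakayama's lemma complete this step.

\emph{Step 2: two positions in the same degree.} Suppose that $(i,z)$ and $(i+1,z)$ are positions of $\Omega$. Let $\omega$ be the diagram with entries $1$ at these positions and $0$ elsewhere. We show that $\omega\in\mathcal G_{(p)}$. Let
\[D_0=\{a_0,\dots,a_i,b_{i+1},\dots,b_s\},\]
so that $a_i<z<b_{i+1}$. Choose $N>b_s$ with $N+1$ a power of $p$, and let $C=J\setminus(D_0\cup\{z\})$, which is nonempty. Consider an extension
\[0\to\Sigma_C*L_{z-1}\to G\to\Sigma_C*L_{z+1}\to0.\]
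For $t\in C$, neither outer term has cohomology after twisting by $-t$. For $t\in D_0$, both have cohomology only in degree $\nu_{C\cup\{z\}}(t)$. For $t=z$, we have $L_{z+1}(-z)=\OO$ and $L_{z-1}(-z)=\OO(-2)$, so the connecting homomorphism is an endomorphism $\theta$ of $V_z\Sigma_C=\bigotimes_{y\in C}V_zL_y$. Lemma \ref{lem:module} thus gives a Betti diagram
\[\textstyle\beta'+\binom Nz\dim(\ker\theta)\,\omega,\]
where $\beta'$ does not depend on the extension and is supported on the positions of the degree sequence $D_0$. Since $G$ lives on $\PP^{|C|+1}$ and $|D_0\cup\{z\}|=s+2$, this diagram satisfies \eqref{eq:HK} by \eqref{eq:coord}. So it lies in $\cB(\Omega)$. As $\binom Nz$ is prime to $p$, it suffices to find extensions with $\dim\ker\theta=0$ and with $\dim\ker\theta=1$.

Fix $y\in C$, and let $\nu\in\{0,1\}$ be the degree in which $L_y(-z)$ has cohomology. A vector in $V_zL_y$ is a morphism $L_{z+1}\to L_y[\nu]$ in the derived category. By Serre duality, a functional on $V_zL_y$ is a morphism $L_y\to L_{z-1}[1-\nu]$. Their product is a morphism
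\[L_y*L_{z+1}\to(L_{z-1}*L_y)[1]\cong(L_y*L_{z-1})[1].\]
Multiplying by $\Sigma_{C\setminus y}$ gives an extension class. Up to sign, its $\theta$ acts on the factor $V_zL_y$ by the rank one map formed from the vector and the functional, and as the identity on the other factors. Since $\theta$ is linear in the extension class, we obtain every $\theta=\sum_y\id\otimes\dots\otimes\theta_y\otimes\dots\otimes\id$, with $\theta_y$ an arbitrary endomorphism of $V_zL_y$. The identity has this form, and has kernel zero. For a kernel of dimension one, take $\theta_y=\operatorname{diag}(0,\lambda_y,\dots,\lambda_y)$, where no nonempty subfamily of the scalars $\lambda_y$ has sum zero.

\emph{Step 3: all diagrams and all fields.} For each $j$, the indices $i$ with $a_i\le j\le b_i$ form an interval. So every element of $\Lambda(\Omega)$ is the sum of an element supported on the path and an integer combination of diagrams $\omega$ from Step 2. Hence $\mathcal G_{(p)}=\Lambda(\Omega)_{(p)}$.

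If $\kk$ is finite, apply this to an infinite field $\kk'$ that is a union of finite extensions of $\kk$ of degree prime to $p$. A module over $\kk'[x_1,\dots,x_n]$ is defined over one of these extensions. Restricting scalars from there to $S$ multiplies its Betti diagram by the degree of the extension. So the equality holds over $\kk$ as well. Since $p$ was arbitrary, $\mathcal G=\Lambda(\Omega)$.

\emph{Step 4: the diagram $\gamma$.} By Theorem \ref{thm:BS}, finitely many elements $\rho_1,\dots,\rho_u$ of $\cB(\Omega)$ span $\cC(\Omega)$. Every lattice point of $\cC(\Omega)$ is a nonnegative integer combination of the $\rho_j$ plus a lattice point $\sum_j x_j\rho_j$ with $0\le x_j<1$. There are finitely many points of the latter kind. Write each as $\beta^+-\beta^-$ with $\beta^\pm\in\cB(\Omega)$, and let $\gamma$ be the sum of all the $\beta^-$. This $\gamma$ has the required property. Finally, if a lattice point $\beta$ of the cone has distance more than $\|\gamma\|$ from the relative boundary, then $\beta-\gamma\in\cC(\Omega)$, and so $\beta\in\cB(\Omega)$.
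\end{proof}

\begin{theorem}[Main Theorem, Part 2]\label{thm:pure}
Let $\kk$ be any field, let $d_0<\dots<d_s$ be integers, and let $0\le c\le s\le n$. There is a constant $\kappa$ such that every diagram $\sum_{l=c}^s c_l\,\pi(d_0,\dots,d_l)$ with integer entries and with all $c_l\ge\kappa$ is the Betti diagram of an $S$-module.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:window} with $a_i=b_i=d_i$. The cone is spanned by the $\pi(d_0,\dots,d_l)$ with $c\le l\le s$. Write $\gamma$ as a combination of these, and let $\kappa$ be the largest coefficient.
\end{proof}

When $c=s$, the modules obtained have codimension and projective dimension $s$, so they are Cohen-Macaulay. This proves \cite[Conjecture 6.1]{EFW}.

\section{The boundary of the cone}

We close with $k$-linear resolutions, that is, pure resolutions of type $(0,k,k+1,\dots)$ with $k\ge2$. Here the realization by Stanley-Reisner rings in \cite{EnS} also extends, as a short consequence of known results, and it shows that the constant in Theorem \ref{thm:pure} cannot be omitted.

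For a diagram of this type, define $m_1,\dots,m_n$ by $\beta_{i+1,i+k}=\sum_j\binom{j-1}im_j$. This change of coordinates is unimodular. Call a sequence of length $n$ \emph{admissible} if it lists the first $n$ values of the Hilbert function of a standard graded algebra with at most $k$ generators. By \cite{Murai} and \cite[Proposition 2.3]{HSV}, the admissible sequences are exactly the sequences $(m_j)$ of the quotients of $S$ by nonzero ideals with $k$-linear resolutions, and each comes from a strongly stable ideal. By \cite{AHH}, such an ideal has the same Betti numbers as the edge ideal of a shifted $k$-uniform hypergraph on $n+k-1$ vertices. For $k=2$, these hypergraphs are the threshold graphs.

The pure diagram $\pi^l=\pi(0,k,\dots,k+l-1)$ is the Betti diagram of $S/(x_1,\dots,x_l)^k$. It has $m_j=h_j:=\binom{j+k-2}{k-1}$ for $j\le l$ and $m_j=0$ for $j>l$. Put $\pi^0=\pi(0)$ and $m_{n+1}=0$. A diagram $\beta=\sum_{l=0}^nc_l\pi^l$ then has
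\[c_0=\beta_{0,0}-m_1,\qquad c_l=\frac{m_l}{h_l}-\frac{m_{l+1}}{h_{l+1}}\quad(l\ge1).\]

\begin{proposition}\label{prop:klinear}
An integer diagram $\beta=\sum_{l=0}^nc_l\pi^l$ is a Betti diagram if and only if $c_0\ge0$ and $(m_j)$ is a sum of admissible sequences. In that case it is realized by a direct sum of $\beta_{0,0}$ quotients by edge ideals of shifted $k$-uniform hypergraphs, possibly without edges. These conditions hold whenever $c_0\ge0$ and $c_l\ge1$ for all $l\geq1$.
\end{proposition}

\begin{proof}
The conditions are sufficient by the results just quoted. Conversely, let $M=F/K$ have Betti diagram $\beta$, where $F$ is free of rank $\beta_{0,0}$, and extend $\kk$ to be infinite. In generic coordinates, the reverse lexicographic initial submodule of $K$ has the same Hilbert series and regularity as $K$; see \cite{BSt} and \cite[\S20.5]{Eis}. It is a direct sum of monomial ideals $I_j$ with no elements of degree less than $k$, so each $I_j$ is zero or has a $k$-linear resolution. The Hilbert series determines a diagram of this type, so $\beta=\sum_j\beta(S/I_j)$.

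For the last claim, write $m_j=\alpha_jh_j+r_j$ with $0\le r_j<h_j$. Subtract from $(m_j)$ the admissible sequences $(h_1,\dots,h_{j-1},r_j,0,\dots,0)$ for $2\le j\le n$. In the remainder, the coefficient of $\pi^n$ is $\alpha_n\geq0$, and the coefficient of $\pi^l$ for $1\le l<n$ is $\alpha_l-\alpha_{l+1}-1$. The latter is an integer greater than $c_l-2\ge-1$. So the remainder is also a sum of admissible sequences.
\end{proof}

\begin{example}
Let $k,n\ge3$. For every $m\ge1$, the diagram with $\beta_{0,0}=m$ and $(m_j)=(m,1,2,0,\dots,0)$ is a lattice point of the cone, since $1/h_2\ge2/h_3$. It is not a Betti diagram. In a sum of admissible sequences with second entry $1$, only one summand can have a nonzero third entry, and that entry is at most $1$. So $\kappa=0$ fails for every $k\ge3$, at infinitely many lattice points.
\end{example}

\begin{remark}
Direct sums of Stanley-Reisner rings cannot replace the modules in Theorem \ref{thm:pure} for general types. For instance, no cyclic module has a pure resolution of type $(0,1,3,4)$, because an ideal generated by linear forms has a linear resolution.
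\end{remark}

\begin{remark}
Theorem \ref{thm:window} says that $\Lambda(\Omega)\cap\cC(\Omega)$ is the normalization of the semigroup $\cB(\Omega)$. It also shows that a ray missing infinitely many lattice points, such as those in \cite{EES}, lies in the relative boundary of $\cC(\Omega)$ for every window containing it. We leave open which lattice points near the boundary are Betti diagrams in general, and how large $\kappa$ and $\gamma$ need to be.
\end{remark}

\end{document}
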